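\documentclass[a4paper]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\def\EE{{\mathbb E}}
\def\RR{{\mathbb R}}
\def\ind{{\mathbf{1}}}
\def\eps{\varepsilon}
\def\oE{\overline{E}}
\def\oM{\overline{M}}
\def\Gcal{{\mathcal G}}
\def\Hcal{{\mathcal H}}

\begin{document}
\title{The query complexity of matching\\ in bipartite graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The matching number of a graph with $n$ vertices and maximum degree
$\Delta$ can be estimated within $\eps n$ from a number of queries that
does not depend on $n$. For bipartite graphs and every fixed
$\Delta\geq 3$, we show that the optimal number of queries is
$\exp(\eps^{-1/2})$, up to logarithmic factors in the exponent. Thus no
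algorithm is polynomial in $1/\eps$, even for $\Delta=3$, but an
exponential dependence on $1/\eps$ can be avoided. The upper bound
averages the conditional expectations of an optimal solution after
correcting them by electrical flows, and it holds for fractional
matchings in all graphs. The lower bound comes from an analysis of
belief propagation on a branching process with hidden types.
\end{abstract}

{\bf AMS Subject Headings:} 68Q17, 68W20, 05C70, 60C05.

\section{Introduction}

Following work of Parnas and Ron \cite{pr07}, Nguyen and Onak
\cite{no08} showed that the matching number of a graph of bounded degree
can be estimated by inspecting a bounded number of its vertices. The
model is as follows. Let $\Gcal_{n,\Delta}$ be the set of simple graphs
on $\{1,\dots,n\}$ with maximum degree at most $\Delta$, each given by
ordered adjacency lists. A query names a vertex and returns its list.
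Queries may be adaptive. We write $\nu(G)$ for the size of a maximum
matching of $G$. Let $q_\Delta(\eps)$ be the least $q$ such that, for
every $n$, there is a randomised algorithm which makes at most $q$
queries and, on every bipartite $G\in\Gcal_{n,\Delta}$, outputs a number
within $\eps n$ of $\nu(G)$ with probability at least $2/3$. Our main
result determines how this quantity depends on $\eps$.

\begin{theorem}\label{the:main}
There are absolute constants $c,C,\eps_0>0$ such that for all
$\Delta\geq 3$ and $0<\eps\leq\eps_0$,
\[
\exp\left(\frac{c}{\sqrt{\eps}\,\log(1/\eps)}\right)\leq q_\Delta(\eps)\leq
\exp\left(C\sqrt{\frac{\Delta}{\eps}}\,\log^2\frac{\Delta}{\eps}\right).
\]
In particular, for every fixed $\Delta\geq3$ we have
$\log q_\Delta(\eps)=\eps^{-1/2+o(1)}$ as $\eps\to0$.
\end{theorem}

By K\"onig's theorem, the same statement holds for the size of a minimum
vertex cover or of a maximum independent set in a bipartite graph.

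The algorithm of \cite{no08} makes $2^{\Delta^{O(1/\eps)}}$ queries.
Yoshida, Yamamoto and Ito \cite{yyi12} reduced this to
$\Delta^{O(1/\eps^2)}(1/\eps)^{O(1/\eps)}$. The qualitative counterpart
of these results, the continuity of $\nu(G)/n$ under local weak
convergence, was proved by Elek and Lippner \cite{el10} and by
Bordenave, Lelarge and Salez \cite{bls13}. Whether
$\mathrm{poly}(\Delta/\eps)$ queries suffice was asked in
\cite[Problem 39]{sub}. Behnezhad, Roghani and Rubinstein \cite{brr23}
gave a negative answer with a lower bound $\Delta^{\Omega(1/\eps)}$, for
graphs whose degree is large compared with $1/\eps$. This leaves the
case where the degree is fixed and $\eps$ tends to zero. To our
knowledge, no lower bound superpolynomial in $1/\eps$ had been stated in
this case, and no algorithm with $\exp(o(1/\eps))$ queries was known,
even for bipartite graphs of maximum degree three.
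Theorem \ref{the:main} provides both. It also shows that the bound of
\cite{brr23} cannot hold for bipartite graphs of fixed degree.

Our upper bound gives access to the matching itself, and not only to its
size. A fractional matching of $G=(V,E)$ is a vector $x\in\RR_+^E$ with
$\sum_{e\ni v}x_e\leq1$ for all $v$. Its size is $\sum_ex_e$, and the
maximum size is denoted by $\nu^*(G)$. For bipartite graphs,
$\nu^*(G)=\nu(G)$. A local rule with budget $Q$ computes any one
coordinate of such a vector with at most $Q$ queries (see Definition
\ref{def:rule}).

\begin{theorem}\label{the:rule}
There is an absolute constant $C$ such that for all $n$, $\Delta\geq3$
and $0<\eps\leq1$, there is a local rule with budget
$\exp\big(C\sqrt{\Delta/\eps}\,\log^2(\Delta/\eps)\big)$ which outputs,
on every $G\in\Gcal_{n,\Delta}$, a fractional matching of expected size
at least $\nu^*(G)-\eps n$. For bipartite inputs, the output can be
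taken to be a matching.
\end{theorem}

A local rule yields an estimator, so this budget is also optimal for
fixed $\Delta$, up to logarithmic factors in the exponent. Two
limitations should be noted. First, we bound queries and not running
time: the rule is obtained from a minimax argument. Second, for the
matching number of non-bipartite graphs our lower bound applies, but our
upper bound concerns $\nu^*$ only. We do not know whether the exponent
is still $1/2$ there.

We use several ideas from earlier work. Conditional probabilities given
a neighbourhood were used by Aldous \cite{ald92} to build an almost
feasible fractional assignment. Electrical flows are a standard tool for
flows and matchings \cite{ckmst11,mad13}. Solving a linear system by
random walks goes back to von Neumann and Ulam \cite{fl50}; see
\cite{akp19} for its use in sublinear algorithms. The passage from
random to worst-case inputs is Yao's principle \cite{yao77}, and
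Cs\'oka \cite{cso12} used a related convexity argument for local
algorithms. For the lower bound, the idea of hiding long augmenting
paths in a layered random graph with misleading connections comes from
\cite{brr23}. The new ingredients are the martingale structure of the
electrical corrections, which is responsible for the square root, and a
bound on likelihood ratios that holds for every small explored tree.

Section \ref{sec:over} outlines the two proofs. In Section
\ref{sec:mart} we construct a rule for inputs drawn from a known
distribution, and in Section \ref{sec:worst} we deduce Theorem
\ref{the:rule}. Section \ref{sec:bp} compares two branching processes.
In Section \ref{sec:appl} we realise them by finite graphs and prove
Theorem \ref{the:main}.

\section{Local rules and overview of the proof}\label{sec:over}

\begin{definition}\label{def:rule}
A local rule with budget $Q$ is a procedure which, given a random seed
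$\omega$ independent of $G$ and an edge $e$ of $G$, makes at most $Q$
queries and returns a number $x_e=x_e(G,\omega)$. Its output is the
vector $(x_e)_{e\in E}$, all coordinates being computed with the same
seed.
\end{definition}

The rest of this section is informal and is not used in the proofs.

Suppose that $G$ is drawn from a known distribution, and let $x^\circ$
be a nearly optimal fractional matching. An edge $e$ which has seen a
part of the graph can compute the conditional expectation of
$x^\circ_e$. As it sees more, these guesses form a martingale $X^t_e$.
The vector $X^t$ has the right expected size. It need not satisfy the
vertex constraints, because adjacent edges have seen different things.

We restore the constraints by adding an electrical flow. For matchings,
the linear system defining this flow is diagonally dominant, so one
coordinate of the flow can be estimated from polynomially many random
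walks. We let the view at time $t+1$ consist of the views at time $t$
along such walks. Each step then multiplies the number of queries by
$\mathrm{poly}(\Delta/\eps)$.

The corrected vector may have negative coordinates. The key fact is that
the corrections are, up to a negligible error, martingale differences.
This follows from the symmetry of the electrical operator, used as in
the mass-transport principle \cite{al07}. Their total variance is
bounded by that of the martingale $X^t$. Ignoring logarithms, the
average of $T$ corrected vectors is therefore a positive vector plus a
fluctuation of order $1/T$. Its negative part is quadratic in the
fluctuation, hence of order $1/T^2$, and $T\approx\eps^{-1/2}$ is
enough.

For the lower bound, take a ladder of length $N\approx1/\eps$ and remove
one corner at each end. It has a perfect matching if and only if the two
corners have opposite colours. Now take a large random covering graph,
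and rewire at random a proportion $\delta$ of its edges, where $\delta$
is a small multiple of $\eps$. The two cases still have different
matching numbers. The graph is locally a tree and, away from the ends,
nothing indicates which edges are rungs. A path of length $t$ therefore
moves diffusively along the ladder. It crosses the ladder without using
a rewired edge with probability about $\exp(-N^2/t-\delta t)$, which is
at most $\exp(-N\sqrt\delta)$. Here $N\sqrt\delta$ is of order
$\eps^{-1/2}$. To handle adaptive algorithms, we turn this estimate into
an inequality for the belief propagation messages on an arbitrary finite
tree.

\section{Analysis of the conditional expectations}\label{sec:mart}

In this section we fix $n$, $\Delta\geq3$, $0<\eps\leq1$ and a
probability distribution $\mu$ on $\Gcal_{n,\Delta}$. We set
\[
\eta=\frac{\eps}{8\Delta},\qquad \Lambda=1+\log_2\frac1\eta,\qquad
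T=\left\lceil\Lambda\eta^{-1/2}\right\rceil,\qquad
K=\left\lceil\eta^{-32}\right\rceil.
\]
We will often use that $\Delta+1\leq\eta^{-1}$ and
$4\sqrt\Delta\leq\eta^{-1}$.

\subsection{The electrical operator}

Let $G=(V,E)\in\Gcal_{n,\Delta}$. We attach to each vertex $v$ a
\emph{stub}, that is, an additional edge whose only endpoint is $v$. Let
$\oE$ be the set of edges and stubs, and define
$B:\RR^{\oE}\to\RR^V$ by $(Bu)_v=\sum_{e\ni v}u_e$. Fractional matchings
correspond to nonnegative solutions of $Bx=1$, the stubs carrying the
slack.

Given conductances $c\in[\eta,1]^{\oE}$, we define
\[
L=B\,\mathrm{diag}(c)\,B^{\top},\qquad \Gamma=B^{\top}L^{-1}B,\qquad
D_v=\sum_{e\ni v}c_e.
\]
The \emph{$c$-walk} at a vertex $v$ chooses $e\ni v$ with probability
$c_e/D_v$. It stops if $e$ is the stub, and otherwise moves to the other
endpoint of $e$. We denote by $v_0,\dots,v_{\tau-1}$ the vertices it
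visits. Products and quotients of vectors are taken coordinatewise.

\begin{lemma}\label{lem:op}
The matrix $L$ is invertible and $\Gamma$ is symmetric. For every
$u\in\RR^{\oE}$,
\begin{equation}\label{eq:proj}
B(c\,\Gamma u)=Bu,\qquad \sum_e c_e(\Gamma u)_e^2=\sum_e u_e(\Gamma u)_e,
\end{equation}
and
\begin{equation}\label{eq:walk}
(\Gamma u)_e=\sum_{v\in e}\EE\left[\sum_{j<\tau}(-1)^j
\frac{(Bu)_{v_j}}{D_{v_j}}\,\middle\vert\,v_0=v\right].
\end{equation}
If $|u|\leq\beta$ in every coordinate, then $|\Gamma u|\leq2\beta\eta^{-3}$.
\end{lemma}
\begin{proof}
We have $L=\mathrm{diag}(D)(I+\Pi)$, where $\Pi$ is the transition
matrix of the $c$-walk. At each step the walk stops with probability at
least $\eta/(\Delta+1)\geq\eta^2$. Hence
$(I+\Pi)^{-1}=\sum_j(-\Pi)^j$, which gives (\ref{eq:walk}). The last
claim follows from $|(Bu)_v|/D_v\leq\beta/\eta$ and
$\EE\tau\leq\eta^{-2}$. Finally, (\ref{eq:proj}) follows from
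$B\,\mathrm{diag}(c)\,\Gamma=B$ and
$\Gamma\,\mathrm{diag}(c)\,\Gamma=\Gamma$.
\end{proof}

\subsection{Views}

For each $G$ fix a maximum fractional matching $x^*$. Define $x^\circ$
by $x^\circ_e=(1-(\Delta+1)\eta)x^*_e+\eta$ for $e\in E$, and on the
stubs by the condition $Bx^\circ=1$. Then $\eta\leq x^\circ\leq1$ on
$\oE$, and
\begin{equation}\label{eq:target}
\sum_{e\in E}x^\circ_e\geq\nu^*(G)-\frac{(\Delta+1)\eta n}{2}
\geq\nu^*(G)-\frac{\eps n}{12}.
\end{equation}

Let $G$ have law $\mu$. The seed $\omega$ contains an independent source
of randomness for each pair formed by an integer $t\geq0$ and a possible
edge or stub. A \emph{field} is a bounded function $u_e(G,\omega)$ of
$G$, $\omega$ and $e\in\oE$. We write
\[
\int u=\frac1n\,\EE\sum_{e\in\oE}u_e,\qquad
\|u\|=\left(\int u^2\right)^{1/2}.
\]
This is integration against a measure on the triples $(G,\omega,e)$, of
total mass at most $1+\Delta/2\leq\Delta$.

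We will define \emph{views} $V_t(e)$, each taking finitely many values
and determining the earlier views of $e$. A field is \emph{$t$-local} if
$u_e$ is a function of $V_t(e)$. We denote by $\EE_t$ the conditional
expectation given $V_t$ for the above measure, that is, the orthogonal
projection onto the $t$-local fields. We set
\[
X^t=\EE_t\,x^\circ,\qquad c^i=\min_{t\leq2i}X^t.
\]
On views of measure zero we put $X^t=1$. In this way $X^t$ and $c^i$ are
defined for every graph in $\Gcal_{n,\Delta}$, and take values in
$[\eta,1]$. Other conditional expectations are set to zero on such
views. Let $\Gamma_i$ be the operator $\Gamma$ for the conductances
$c^i$.

The view $V_0(e)$ is the set of endpoints of $e$. For
$t\in\{2i,2i+1\}$, we use the source of randomness of $(t,e)$ to run $K$
independent $c^i$-walks from each endpoint of $e$, each cut off after at
most $K$ vertices. The view $V_{t+1}(e)$ consists of $V_t(e)$, these
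trajectories, and the views $V_t(f)$ of all $f\in\oE$ incident to a
vertex on them. Since $c^i$ is $t$-local, these views are all that is
needed to run the walks. If $V_t$ can be computed with $Q_t$ queries,
then
\begin{equation}\label{eq:cost}
Q_{t+1}\leq Q_t+2K^2\big(1+(\Delta+1)Q_t\big),\qquad\text{so that}\qquad
Q_t\leq\eta^{-O(t)}.
\end{equation}

\begin{lemma}\label{lem:solve}
Let $t\in\{2i,2i+1\}$ and let $u$ be a $t$-local field with
$|u|\leq\beta$. Then
$\|\Gamma_iu-\EE_{t+1}\Gamma_iu\|\leq\beta\eta^{12}$.
\end{lemma}
\begin{proof}
Replace each expectation in (\ref{eq:walk}) by the empirical mean over
the $K$ truncated walks in $V_{t+1}(e)$. This defines a $(t+1)$-local
field. Condition on $G$ and on all views at time $t$. Each term of the
inner sum is at most $\beta/\eta$ in absolute value, and $\tau$ is
dominated by a geometric variable of parameter $\eta^2$. So truncation
causes a bias of at most $\beta\eta^{-3}(1-\eta^2)^K$, and the empirical
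mean has standard deviation at most $\beta\eta^{-3}\sqrt{2/K}$. The sum
of these two quantities is at most $2\beta\eta^{13}$. An edge has at
most two endpoints and the total mass is at most $\Delta$. Hence our
$(t+1)$-local field is within
$4\sqrt\Delta\,\beta\eta^{13}\leq\beta\eta^{12}$ of $\Gamma_iu$, and so
is the orthogonal projection.
\end{proof}

The next lemma explains the choice of the running minimum as
conductance.

\begin{lemma}\label{lem:qv}
For every $r\geq1$,
\[
\sum_{t<r}\int\frac{(X^{t+1}-X^t)^2}{\min_{s\leq t}X^s}\leq2\Delta\Lambda.
\]
\end{lemma}
\begin{proof}
For $m\in[\eta,1]$ we have $1/m\leq\sum_j2^{j+1}\ind(m\leq2^{-j})$,
where $j$ runs over the at most $\Lambda$ integers in
$[0,\log_2(1/\eta)]$. Let $\sigma_j$ be the first $t$ with
$X^t\leq2^{-j}$. Since $X^t$ is a martingale with values in $[0,1]$,
\[
\sum_{t<r}\int\ind(\sigma_j\leq t)(X^{t+1}-X^t)^2
\leq\int\ind(\sigma_j<r)(X^r)^2
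\leq\int\ind(\sigma_j<r)X^{\sigma_j}\leq2^{-j}\Delta.
\]
It remains to multiply by $2^{j+1}$ and to sum over $j$.
\end{proof}

\subsection{Corrections and averaging}

\begin{proposition}\label{prop:corr}
There are $(2i+2)$-local fields $Z^i$, $0\leq i<2T$, with
$\EE_{2i}Z^i=0$ and
\begin{equation}\label{eq:feas}
\frac1n\,\EE\sum_{v}\left|\big(B(X^{2i}+Z^i)\big)_v-1\right|\leq\eta^3,
\end{equation}
such that the numbers $a_i=\int(Z^i)^2/c^i$ satisfy
$\sum_{i<2T}a_i\leq5\Delta\Lambda$.
\end{proposition}
\begin{proof}
Fix $i$ and write $c=c^i$, $\Gamma=\Gamma_i$ and $u=x^\circ-X^{2i+1}$.
Note that $\|u\|\leq\sqrt\Delta$, and that $u$ is orthogonal to all
$(2i+1)$-local fields. We define
\[
Y=c\,\Gamma u,\qquad Y'=\EE_{2i+2}Y,\qquad U=\EE_{2i}Y,\qquad
Z^i=X^{2i+1}-X^{2i}+Y'-U.
\]
Clearly $Z^i$ is $(2i+2)$-local and $\EE_{2i}Z^i=0$.

We first show that $Y$ is close to $Y'$. Let $\chi$ be the indicator of
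the stubs. Since $Bx^\circ=1=B\chi$, we have
$\Gamma u=\Gamma(\chi-X^{2i+1})$, and $\chi-X^{2i+1}$ is
$(2i+1)$-local and bounded by one. As $c$ is $2i$-local and at most one,
Lemmas \ref{lem:op} and \ref{lem:solve} give
\begin{equation}\label{eq:Y}
|Y|\leq2\eta^{-3},\qquad \|Y-Y'\|\leq\|(Y-Y')/c\|\leq\eta^{12}.
\end{equation}

Next we show that $U$ is small. For each $(G,\omega)$ the matrix
$\Gamma$ is symmetric, so
\[
\|U\|^2=\int UY=\int(cU)\,\Gamma u=\int u\,\Gamma(cU)
=\int u\,\big(\Gamma(cU)-\EE_{2i+1}\Gamma(cU)\big).
\]
The field $cU$ is $2i$-local and bounded by $2\eta^{-3}$. By Lemma
\ref{lem:solve}, the last integral is at most
$2\eta^9\sqrt\Delta\leq\eta^8$. Thus $\|U\|\leq\eta^4$.

By (\ref{eq:proj}) we have $B(X^{2i+1}+Y)=1$, and therefore
$B(X^{2i}+Z^i)-1=B(Y'-Y-U)$. The left-hand side of (\ref{eq:feas}) is
then at most $2\int|Y'-Y-U|\leq4\sqrt\Delta\,\eta^4\leq\eta^3$.

It remains to bound $a_i$. From (\ref{eq:proj}) and (\ref{eq:Y}) we get
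\[
\int\frac{Y^2}{c}=\int\frac{Yu}{c}\leq\int\frac{Y'u}{c}+\frac{\eta^{11}}2
=\int\frac{Y'(X^{2i+2}-X^{2i+1})}{c}+\frac{\eta^{11}}2,
\]
where the last step uses that $Y'/c$ is $(2i+2)$-local. Since $c$ is
$2i$-local, we also have $\int(Y'-U)^2/c\leq\int Y'^2/c\leq\int Y^2/c$.
Applying $ab\leq(a^2+b^2)/2$ in the last display, we obtain
\[
\int\frac{(Y'-U)^2}{c}\leq\int\frac{Y^2}{c}
\leq\int\frac{(X^{2i+2}-X^{2i+1})^2}{c}+\eta^{11}.
\]
Consequently
\[
a_i\leq2\sum_{t\in\{2i,2i+1\}}\int\frac{(X^{t+1}-X^t)^2}{c^i}+2\eta^{11}.
\]
For both values of $t$ we have $c^i\geq\min_{s\leq t}X^s$. By Lemma
\ref{lem:qv}, $\sum_{i<2T}a_i\leq4\Delta\Lambda+4T\eta^{11}\leq5\Delta\Lambda$.
\end{proof}

\begin{proposition}\label{prop:avg}
There is a local rule with budget $\eta^{-O(T)}$ whose output $y$ is a
fractional matching for every $G\in\Gcal_{n,\Delta}$ and every seed, and
such that, for $G$ of law $\mu$,
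\[
\EE\sum_{e\in E}y_e\geq\EE\,\nu^*(G)-\frac{5\eps n}{12}.
\]
The constant in the budget is absolute.
\end{proposition}
\begin{proof}
We have $\sum_{j\leq T}1/j\leq1+\log T\leq\Lambda$. Averaging over
$s\in\{0,\dots,T-1\}$, we find an $s$ for which
\begin{equation}\label{eq:window}
\sum_{j=1}^T\frac{a_{s+j}}{j}\leq\frac{5\Delta\Lambda^2}{T}.
\end{equation}
For $1\leq j\leq T$ we define
\[
A_j=\sum_{i=s+1}^{s+j}X^{2i},\qquad S_j=\sum_{i=s+1}^{s+j}Z^i,\qquad
\text{and we set}\qquad x=\frac{A_T+S_T}{T}.
\]
The fields $A_j$ and $S_{j-1}$ are $2(s+j)$-local, so $S_{j-1}/A_j$ is
orthogonal to $Z^{s+j}$. Moreover $A_j\geq A_{j-1}$ and
$A_j\geq jc^{s+j}$. Hence
\[
\int\frac{S_j^2}{A_j}=\int\frac{S_{j-1}^2}{A_j}+\int\frac{(Z^{s+j})^2}{A_j}
\leq\int\frac{S_{j-1}^2}{A_{j-1}}+\frac{a_{s+j}}{j},
\]
where the terms with $S_0$ are absent for $j=1$. Write $x_+$ and $x_-$
for the positive and negative parts. For $A>0$ and any real $S$ we have
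$(A+S)_-\leq S^2/(4A)$. With (\ref{eq:window}) and
$T^2\geq8\Delta\Lambda^2/\eps$, this gives
\begin{equation}\label{eq:neg}
\int x_-\leq\frac1{4T}\int\frac{S_T^2}{A_T}
\leq\frac{5\Delta\Lambda^2}{4T^2}\leq\frac{5\eps}{32}.
\end{equation}
The indicator of $E$ is $0$-local and $\EE_0x=\EE_0x^\circ$, so that
$\EE\sum_{e\in E}x_e=\EE\sum_{e\in E}x^\circ_e$.

Let $b_v=\sum_{e\in E,\,e\ni v}(x_e)_+$, and for $e=vv'\in E$ put
\[
y_e=\frac{(x_e)_+}{\max(1,b_v,b_{v'})}.
\]
This is always a fractional matching, and
$\sum_{e\in E}y_e\geq\sum_{e\in E}x_e-\sum_v(b_v-1)_+$. Since
$b_v\leq(Bx)_v+(Bx_-)_v$, it follows from (\ref{eq:feas}) and
(\ref{eq:neg}) that
\[
\frac1n\,\EE\sum_v(b_v-1)_+\leq\eta^3+\frac{5\eps}{16}\leq\frac\eps3.
\]
Together with (\ref{eq:target}), this is the claimed bound on the size.
Finally $x$ is $4T$-local, so the budget follows from (\ref{eq:cost}).
\end{proof}

\section{From random inputs to arbitrary inputs}\label{sec:worst}

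We now remove the dependence on $\mu$ and round the output. The notation
is that of the previous section. Note that
$T\log(1/\eta)=O(\sqrt{\Delta/\eps}\,\log^2(\Delta/\eps))$.

\begin{proof}[Proof of Theorem \ref{the:rule}]
Consider all local rules that respect the budget of Proposition
\ref{prop:avg} and always output a fractional matching $y$. To such a
rule associate its loss vector
$\big(\nu^*(G)-\EE\sum_ey_e(G,\omega)\big)_G$, indexed by the finite set
$\Gcal_{n,\Delta}$. The set of loss vectors is convex, because the seed
can be used to choose between two rules. Suppose that it is disjoint
from the open convex set of vectors whose coordinates are all less than
$\eps n/2$. A separating linear form has nonnegative coefficients. After
normalisation, it is a distribution $\mu$ under which every rule has
mean loss at least $\eps n/2$. This contradicts Proposition
\ref{prop:avg}. Hence some rule has loss less than $\eps n/2$ on every
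graph, which proves the first assertion.

For bipartite graphs, we use the standard rounding of one binary digit
at a time along alternating trails. Let $b=\lceil\log_2(1/\eta)\rceil$
and $\ell=\lceil\eta^{-2}\rceil$. Round every value down to a multiple
of $2^{-b}$, at a cost of at most $\eta|E|$. Then perform the following
step for $j=b,\dots,1$.

Call an edge odd if its value is an odd multiple of $2^{-j}$. At each
vertex, pair the odd edges in the order of the adjacency list, leaving
at most one unpaired. This splits the odd edges into trails, and the
closed trails have even length. Mark each odd edge independently with
probability $\eta$. Removing the marked edges cuts the trails into
pieces. Subtract $2^{-j}$ from the marked edges and from all edges in
pieces of more than $2\ell$ edges. On each other piece, alternately add
and subtract $2^{-j}$, beginning with an addition at an edge chosen
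canonically from the vertex names (an end edge if the piece is not
closed).

After this step all values are nonnegative multiples of $2^{-j+1}$. The
sum of two paired edges has not increased. A vertex with an unpaired odd
edge had load at most $1-2^{-j}$. So we still have a fractional
matching. An edge lies in a long piece with probability at most
$2(1-\eta)^\ell\leq\eta$, so the expected loss in the step is at most
$2^{-j+1}\eta|E|$.

At the end we have a matching, and the rounding has cost at most
$3\eta|E|\leq\eps n/2$ in expectation. Each of the $b$ steps multiplies
the budget by $O(\ell\Delta)$, which gives a total factor
$\exp(O(\log^2(\Delta/\eps)))$.
\end{proof}

\section{Likelihoods for branching processes with hidden types}\label{sec:bp}

Let $N\geq6$. The ladder has vertices $(j,r)$, with column
$j\in\{-N,\dots,N\}$ and row $r\in\{0,1\}$. Its edges are the rungs
$(j,0)(j,1)$ and the rails $(j,r)(j+1,r)$. Let $F^+$ be the ladder with
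the vertices $(-N,0)$ and $(N,1)$ removed. Let $F^-$ be obtained from
$F^+$ by replacing the two rails $(0,r)(1,r)$ by $(0,r)(1,1-r)$.

Each row of $F^+$ is a path on $2N$ vertices, so $F^+$ has a perfect
matching with $2N$ edges. The graph $F^-$ is isomorphic to the ladder
without $(-N,0)$ and $(N,0)$. It is bipartite with colour classes of
sizes $2N-1$ and $2N+1$, so it has a vertex cover of size $2N-1$.

We regard $F^+$ and $F^-$ as having the same $4N$ vertices and the same
set $\Hcal$ of $12N-6$ half-edges. They differ only in the involutions
$\iota^+$ and $\iota^-$ that pair the half-edges into edges. We set
\[
\delta=\frac1{16N},\qquad
P^\pm(h,h')=(1-\delta)\ind(h'=\iota^\pm h)+\frac{\delta}{|\Hcal|}.
\]
The matrices $P^\pm$ are symmetric and stochastic.

For each sign we define a random ordered tree. The root is a copy of a
uniformly chosen vertex of $F^\pm$. A vertex has one child for each of
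its half-edges, except the half-edge leading to its parent, and its
children are listed in uniformly random order. The child attached to a
half-edge $h$ is entered through a half-edge $h'$ drawn from
$P^\pm(h,\cdot)$, and it is a copy of the vertex carrying $h'$. All
these choices are independent.

An \emph{observation} is a finite rooted ordered tree in which some
leaves are declared unqueried. It stands for the event that each of its
other vertices has, in the random tree, exactly the number of children
shown. Let $O$ be the part of an observation formed by a vertex other
than the root and its descendants, and let $|O|$ be its number of
vertices. We denote by $M^\pm_O(h)$ the probability of $O$ given that
its top vertex is entered through $h$. The probability of $O$ given that
it is attached to the half-edge $h$ of its parent is
\begin{equation}\label{eq:m}
m^\pm_O(h)=(1-\delta)M^\pm_O(\iota^\pm h)+\delta\,\oM^\pm_O,\qquad
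\text{where}\quad\oM^\pm_O=\frac1{|\Hcal|}\sum_{h'}M^\pm_O(h').
\end{equation}
If the top vertex is unqueried, then $M^\pm_O=1$. If it is queried and
has degree $d$, then $M^\pm_O(h)=0$ unless the vertex of $h$ has degree
$d$. In that case $M^\pm_O(h)$ is the product of the messages $m^\pm$ of
the subtrees, averaged over the assignments of the other half-edges to
the children. For $d=3$, with subtrees $O_1,O_2$ and other half-edges
$f,g$, this reads
\begin{equation}\label{eq:M}
M^\pm_O(h)=\tfrac12\left(m^\pm_{O_1}(f)\,m^\pm_{O_2}(g)
+m^\pm_{O_1}(g)\,m^\pm_{O_2}(f)\right).
\end{equation}

We first study $F^+$, and we drop the sign until Proposition
\ref{prop:lr}. If the half-edge $h$ lies in column $j$ and $\iota h$
lies in column $j'$, we define
\[
\rho(h)=2j'-j,\qquad w(h)=\frac{\cosh(\theta\rho(h))}{\cosh(\theta(N-1))},
\qquad\text{where}\quad\theta=\frac{1}{16\sqrt N}.
\]
We call $h$ \emph{central} if $|j|\leq2N/3$. At least half of the
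half-edges are central, and their vertices have degree three.

\begin{lemma}\label{lem:w}
\begin{itemize}
\item[(i)] If the vertex of $\iota h$ has degree less than three, then
$w(h)\geq1$.
\item[(ii)] If it has degree three, with half-edges $\iota h,f,g$, then
$\frac12(w(f)+w(g))\leq(1+\delta/4)w(h)$.
\item[(iii)] If $h$ is central, then $w(h)\leq w_0:=3e^{-\sqrt N/48}$.
\end{itemize}
\end{lemma}
\begin{proof}
The vertices of degree less than three are two leaves, in columns
$\pm N$, and two vertices of degree two, in columns $\pm(N-1)$. The
latter have no neighbour in columns $\pm N$. So $|\rho(h)|\geq N-1$ in
case (i). In case (ii), the numbers $\rho(f),\rho(g)$ are $\rho(h)\pm1$
if $h$ belongs to a rail, and $\rho(h)\pm2$ if it belongs to a rung. The
mean of $w(f)$ and $w(g)$ is thus at most $\cosh(2\theta)w(h)$, and
$\cosh(2\theta)\leq1+4\theta^2=1+\delta/4$. In case (iii),
$|\rho(h)|\leq2N/3+2$, whence $w(h)\leq2e^{-\theta(N/3-3)}\leq w_0$.
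\end{proof}

We now set
\[
R=1+\frac{|\Hcal|}{\delta},\qquad\alpha=\log_2(1+R),\qquad\Phi(s)=Rs^\alpha.
\]
The function $t\mapsto(t+1)^\alpha-t^\alpha$ is increasing and equals
$R$ at $t=1$. Therefore
\begin{equation}\label{eq:Phi}
\Phi(s_1)+R\,\Phi(s_2)\leq\Phi(s_1+s_2)\qquad\text{for }s_1\geq s_2\geq1.
\end{equation}
The next lemma shows that a small observation cannot tell the central
half-edges apart.

\begin{lemma}\label{lem:flat}
Suppose that $\Phi(|O|)w_0\leq\zeta\leq1/2$. Then there is
$\kappa_O\geq0$ such that for all $h\in\Hcal$,
\begin{equation}\label{eq:ind}
m_O(h)\leq R\kappa_O,\qquad|m_O(h)-\kappa_O|\leq\Phi(|O|)\,\kappa_O\,w(h).
\end{equation}
Moreover, $M_O(h)\leq e^{3\zeta}M_O(h')$ for all central $h,h'$.
\end{lemma}
\begin{proof}
We use induction on $|O|$. We will always choose
$\kappa_O\geq\delta\,\oM_O$. This implies the first inequality in
(\ref{eq:ind}), because (\ref{eq:m}) gives
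$m_O(h)\leq(|\Hcal|+\delta)\oM_O$.

If the top vertex is unqueried, take $\kappa_O=1$. If it is queried with
degree less than three, take $\kappa_O=\delta\,\oM_O$. Then
$m_O(h)=\kappa_O$ when the vertex of $\iota h$ has degree three.
Otherwise $w(h)\geq1$ and $|m_O(h)-\kappa_O|\leq R\kappa_O$. In both
cases $M_O$ is constant on the central half-edges, so the last assertion
holds too.

Suppose now that the top vertex is queried with degree three. Name its
subtrees so that $|O_1|\geq|O_2|$, and write $m_1,m_2,\kappa_1,\kappa_2$
for the corresponding quantities. Put $\kappa=\kappa_1\kappa_2$. For any
$f,g$, the induction hypothesis gives
\begin{align*}
|m_1(f)m_2(g)-\kappa|
&\leq|m_1(f)-\kappa_1|\,\kappa_2+m_1(f)\,|m_2(g)-\kappa_2|\\
&\leq\kappa\big(\Phi(|O_1|)w(f)+R\,\Phi(|O_2|)w(g)\big).
\end{align*}
By (\ref{eq:M}) and (\ref{eq:Phi}), whenever $h,f,g$ are the half-edges
of a vertex of degree three,
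\begin{equation}\label{eq:Mflat}
|M_O(h)-\kappa|\leq\Phi(|O|)\,\kappa\,\frac{w(f)+w(g)}2.
\end{equation}
For central $h$ we get $|M_O(h)-\kappa|\leq\zeta\kappa$. This proves the
last assertion, since $(1+\zeta)/(1-\zeta)\leq e^{3\zeta}$. It also
shows that $\oM_O\geq\kappa/4$. We define
\[
\kappa_O=(1-\delta)\kappa+\delta\,\oM_O
\geq(1-\delta)(1+\delta/4)\kappa.
\]
For every $h\in\Hcal$ we have
\[
|M_O(\iota h)-\kappa|\leq(1+\delta/4)\,\Phi(|O|)\,\kappa\,w(h).
\]
Indeed, if the vertex of $\iota h$ has degree three, this follows from
(\ref{eq:Mflat}) and Lemma \ref{lem:w}(ii). If not, then
$M_O(\iota h)=0$ and Lemma \ref{lem:w}(i) applies. Since
$m_O(h)-\kappa_O=(1-\delta)(M_O(\iota h)-\kappa)$, the second inequality
in (\ref{eq:ind}) follows.
\end{proof}

\begin{proposition}\label{prop:lr}
Consider an observation with $s$ vertices other than the root, and
suppose that $\Phi(s)w_0\leq\zeta\leq1/2$. Then its probabilities for
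the two signs are within a factor $e^{3\zeta s}$ of each other.
\end{proposition}
\begin{proof}
We show by induction that $m^+_O(h)$ and $m^-_O(h)$ are within a factor
$e^{3\zeta|O|}$ of each other, for every $h$ and every subtree $O$. The
formula expressing $M_O$ through the messages of the children is the
same for both signs, and it is multilinear with nonnegative
coefficients. So $M^+_O$ and $M^-_O$ are within a factor
$e^{3\zeta(|O|-1)}$. If $\iota^+h\neq\iota^-h$, these two half-edges are
central. By Lemma \ref{lem:flat}, $M^+_O(\iota^+h)$ and
$M^+_O(\iota^-h)$ are then within a factor $e^{3\zeta}$. The induction
step now follows from (\ref{eq:m}). Finally, the probability of the
whole observation is a multilinear function of the messages of the
children of the root, with nonnegative coefficients that do not depend
on the sign.
\end{proof}

\section{Application to the estimation of the matching number}\label{sec:appl}

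We can now prove Theorem \ref{the:main}.

For the upper bound, apply Theorem \ref{the:rule} with $\eps/2$ in place
of $\eps$. Draw a seed and a uniform vertex $v$, and compute
$\frac12\sum_{e\ni v}y_e$. This variable lies in $[0,1/2]$, and for
bipartite $G$ its mean lies between $\nu(G)/n-\eps/2$ and $\nu(G)/n$. By
Chebyshev's inequality, the average of $O(\eps^{-2})$ independent copies
is within $\eps$ of $\nu(G)/n$ with probability at least $2/3$.

For the lower bound it is enough to treat $\Delta=3$. Let
$N=\lfloor1/(20\eps)\rfloor$, and let $k$ be a large integer such that
all the numbers $kP^\pm(h,h')$ are even integers. Take $k$ copies of
each vertex of $F^\pm$, with their half-edges. Consider the pairings of
these half-edges in which, for all $h$ and $h'$, exactly $kP^\pm(h,h')$
copies of $h$ are paired with copies of $h'$. Such pairings exist
because $P^\pm$ is symmetric and stochastic, and we choose one
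uniformly. We name the vertices by a uniform permutation and order each
adjacency list uniformly at random. This defines a random multigraph
$H^\pm$.

Let $G^\pm$ be the bipartite double cover of the simple graph underlying
$H^\pm$. Its vertices are the pairs $(v,0)$ and $(v,1)$, and $(v,0)$ is
joined to $(v',1)$ when $v\neq v'$ are adjacent in $H^\pm$. It has
$n=8Nk$ vertices and maximum degree at most three. A query to $G^\pm$
can be answered with one query to $H^\pm$.

Each edge of a perfect matching of $F^+$ gives at least $(1-\delta)k$
edges of $H^+$, and all these edges are disjoint. In $H^-$, at most
$\delta k|\Hcal|/2\leq6N\delta k$ edges are not copies of edges of
$F^-$, so $H^-$ has a vertex cover of size at most
$(2N-1)k+6N\delta k$. Hence, for every outcome,
\[
\nu(G^+)\geq4Nk(1-\delta)=4Nk-\frac k4,\qquad
\nu(G^-)\leq(4N-2)k+12N\delta k=4Nk-\frac{5k}4.
\]
These bounds differ by $k=n/(8N)>2\eps n$. An estimator therefore
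identifies the sign with probability at least $2/3$. So the laws of its
transcript on $H^+$ and $H^-$, random choices included, are at total
variation distance at least $1/3$.

Suppose that the estimator makes at most $q$ queries, without
repetitions. Let $k$ tend to infinity with $q$ and $N$ fixed. We reveal
the pairing and the types as the queries require them. Given the at most
$3q$ pairs revealed so far, the partner of a free copy of $h$ has type
$h'$ with probability $P^\pm(h,h')+o(1)$. By symmetry it is uniform
among the free copies of $h'$, so with probability $1-o(1)$ it belongs
to a vertex not seen before. Similarly, a query to a name not seen
before hits a vertex whose type is uniform up to $o(1)$. These estimates
are uniform in the algorithm. Hence, with probability $1-o(1)$, the
exploration can be coupled with an exploration of independent copies of
the random tree of Section \ref{sec:bp}.

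In this limiting model, the names of new vertices and the position of
the parent in each adjacency list are uniform, independently of the
trees and of the sign. We regard them as part of the randomness of the
algorithm, and we condition on this randomness. Each query is then
determined by the degrees found so far. A given transcript thus occurs
if and only if a fixed family of observations occurs, one in each
explored tree. Together these observations have at most $3q$ vertices
other than the roots.

Put $\zeta=\Phi(3q)w_0$, and suppose that $q\zeta\leq1/100$. By
Proposition \ref{prop:lr}, the probabilities of each transcript for the
two signs are within a factor $e^{9q\zeta}$ of each other. The total
variation distance is then at most $9q\zeta+o(1)<1/3$, a contradiction.
We conclude that
\[
3qR\,(3q)^\alpha\,e^{-\sqrt N/48}>\frac1{100}.
\]
Since $R\leq192N^2$ and $\alpha=O(\log N)$, this forces
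$\log q=\Omega(\sqrt N/\log N)$ for large $N$, which is the lower bound
of Theorem \ref{the:main}. \qed

\begin{thebibliography}{99}

\bibitem{ald92}
D. Aldous.
Asymptotics in the random assignment problem.
{\em Probab. Theory Related Fields}, 93, 1992.

\bibitem{al07}
D. Aldous and R. Lyons.
Processes on unimodular random networks.
{\em Electron. J. Probab.}, 12, 2007.

\bibitem{akp19}
A. Andoni, R. Krauthgamer and Y. Pogrow.
On solving linear systems in sublinear time.
In {\em Proc. ITCS}, 2019.

\bibitem{brr23}
S. Behnezhad, M. Roghani and A. Rubinstein.
Local computation algorithms for maximum matching: new lower bounds.
In {\em Proc. FOCS}, 2023.

\bibitem{bls13}
C. Bordenave, M. Lelarge and J. Salez.
Matchings on infinite graphs.
{\em Probab. Theory Related Fields}, 157, 2013.

\bibitem{ckmst11}
P. Christiano, J. A. Kelner, A. Madry, D. A. Spielman and S.-H. Teng.
Electrical flows, Laplacian systems, and faster approximation of maximum
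flow in undirected graphs.
In {\em Proc. STOC}, 2011.

\bibitem{cso12}
E. Cs\'oka.
Random local algorithms.
arXiv preprint, 2012.

\bibitem{el10}
G. Elek and G. Lippner.
Borel oracles. An analytical approach to constant-time algorithms.
{\em Proc. Amer. Math. Soc.}, 138, 2010.

\bibitem{fl50}
G. E. Forsythe and R. A. Leibler.
Matrix inversion by a Monte Carlo method.
{\em Math. Tables Other Aids Comput.}, 4, 1950.

\bibitem{mad13}
A. Madry.
Navigating central path with electrical flows: from flows to matchings,
and back.
In {\em Proc. FOCS}, 2013.

\bibitem{no08}
H. N. Nguyen and K. Onak.
Constant-time approximation algorithms via local improvements.
In {\em Proc. FOCS}, 2008.

\bibitem{sub}
Open problems in sublinear algorithms.
{\tt sublinear.info}.

\bibitem{pr07}
M. Parnas and D. Ron.
Approximating the minimum vertex cover in sublinear time and a
connection to distributed algorithms.
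{\em Theoret. Comput. Sci.}, 381, 2007.

\bibitem{yao77}
A. C.-C. Yao.
Probabilistic computations: toward a unified measure of complexity.
In {\em Proc. FOCS}, 1977.

\bibitem{yyi12}
Y. Yoshida, M. Yamamoto and H. Ito.
Improved constant-time approximation algorithms for maximum matchings
and other optimization problems.
{\em SIAM J. Comput.}, 41, 2012.

\end{thebibliography}

\end{document}
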